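# On Chamber-transitive Quadrangles and $C_3$-Geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite thick geometry of type $C_3$ with a chamber-transitive automorphism group is a building or the $A_7$-geometry. This settles the conjecture that there are no flag-transitive anomalous $C_3$-geometries. The proof rests on a prediction of Kantor's conjecture, which we establish unconditionally: in a chamber-transitive action on a finite generalized quadrangle, every vertex stabilizer induces a group of even order on the neighbours of that vertex. In particular, no finite generalized quadrangle has a chamber-transitive group of odd order. It also follows that all panels of a locally finite $\tilde C_2$-building with a type-preserving, chamber-regular lattice have even size.

## 1 Introduction

A geometry of Coxeter type is an incidence geometry whose rank two residues are the generalized polygons prescribed by a Coxeter diagram. Tits showed that such a geometry is covered by a building as soon as its residues of types $C_3$ and $H_3$ are [Tit81]. Finite thick geometries of type $H_3$ do not exist [FH64], so for locally finite thick geometries the only obstruction comes from type $C_3$. Just one finite thick $C_3$-geometry is known that is not a building, namely Neumaier's *$A_7$-geometry* [Neu84]. Any further example is called *anomalous*.

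We will be interested in geometries with a group that is transitive on chambers. In the Euclidean case this is the setting of chamber-transitive lattices, studied by Kantor, Liebler and Tits [KLT87] and by Timmesfeld [Tim87, Tim89] under the assumption that the rank two residues are Moufang. Stamer and Titz Mite recently showed that this assumption is a real restriction in type $\tilde C_2$. They constructed chamber-regular lattices from the non-Moufang generalized quadrangle of order $(3,5)$ [ST25].

In both types, $C_3$ and $\tilde C_2$, the difficulty is that chamber-transitive actions on finite generalized quadrangles are not classified. Kantor conjectured that every quadrangle with such an action is Moufang or, up to duality, one of two examples of orders $(3,5)$ and $(15,17)$ [Kan91]. The completeness of the list in [ST25] depends on this conjecture. Together with a theorem of Seitz [Sei73], the conjecture predicts the following statement, which we prove without further assumptions.

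**Theorem 1.** *Let $G$ act chamber-transitively on a finite generalized quadrangle. Then the stabilizer of each vertex induces a group of even order on the neighbours of that vertex.*

The theorem has content when the valency of the vertex is odd. An anomalous geometry with a chamber-transitive group would produce exactly the kind of action that it forbids.

**Theorem 2 (Main Theorem).** *A finite thick geometry of type $C_3$ with a chamber-transitive automorphism group is a building or the $A_7$-geometry.*

We obtain two consequences for Euclidean types. The first says that non-Moufang residues, as in [ST25], cannot occur in higher rank, even if the geometry is not assumed to come from a building.

**Corollary 3.** *Let $\Delta$ be a locally finite thick geometry of irreducible Euclidean type and rank at least four, with a chamber-transitive automorphism group. Then all rank two residues of $\Delta$ are Moufang. Moreover, $\Delta$ has the $A_7$-geometry as a residue, or its universal 2-cover is a Bruhat–Tits building.*

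**Corollary 4.** *A finite generalized quadrangle of order $(s,t)$ with a chamber-regular action has $s$ and $t$ odd. If a locally finite $\tilde C_2$-building admits a type-preserving, chamber-regular lattice, then each of its panels contains an even number of chambers.*

**Example 5.** Theorem 1 has no analogue for projective planes. The planes of orders 2 and 8 admit chamber-regular Frobenius groups of orders 21 and 657. Whether other planes have chamber-transitive groups of odd order is a well-known open problem. For quadrangles, the actions in [ST25] show that the induced groups can be regular, there of orders four and six.

Aschbacher proved Theorem 2 under the assumption that the rank two residues are classical [Asc84]. Lunardon and Pasini [LP89] and Pasini [Pas93] reduced the general case to geometries whose planes are of the hypothetical kind in Example 5, and we use this reduction. The closest earlier result is due to Yoshiara [Yos96], who records Theorem 2 as a conjecture. He showed that in a counterexample every line lies in an even number of planes and that the automorphism group is not solvable.

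Kantor's conjecture is known for locally 2-transitive groups [BLS21]. Burness, Feng and Lu recently proved it for groups that are primitive on points and on lines [BFL26]. Theorem 1 concerns small local actions and needs no primitivity. We do not prove Kantor's conjecture itself. In particular, we do not classify chamber-regular actions with $s$ and $t$ odd, so the classification in [ST25] remains conditional in that case.

Our trace computations start from Benson's formula [Ben70]. We combine it with the classical fact that an involution has trace zero on a projective 2-adic module. Producing short cycles from commuting automorphisms is also a known device, see [DT06, SV08].

Section 2 collects the counting arguments. In Section 3 we exclude groups of odd order, and in Section 4 we study involutions and prove Theorem 1. Section 5 contains the applications to geometries of higher rank.

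## 2 Generalized quadrangles

In this section we fix notation and derive three consequences of the spectrum of a quadrangle. We refer to [PT09] for background.

### 2.1 Definitions

**Definition 6.** A *generalized quadrangle* is a bipartite graph of diameter four and girth eight in which all valencies are at least three. Its two types of vertices are called *points* and *lines*, and its edges are called *chambers*. It has *order* $(s,t)$ if each line has $s+1$ points and each point lies on $t+1$ lines.

All quadrangles in this article are finite, and every such quadrangle has an order. We put
$$u=(s+1)(t+1),\qquad v=st+1,$$
so that $u=v+s+t$. There are $(s+1)v$ points and $(t+1)v$ lines, and $s\le t^2$ by Higman's inequality [PT09, 1.2.1, 1.2.3].

Two distinct points on a common line are called *collinear*. A point that is not on a line $L$ is collinear with exactly one point of $L$. Hence there are no triangles, and two disjoint lines are met by exactly $s+1$ lines.

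Automorphisms preserve types and act on the right. Groups acting on a quadrangle are assumed to act faithfully.

**Observation 7.** If a group fixes a point and a line, then it fixes the unique shortest path between them. So if a group fixes a chamber, its fixed subgraph is connected. If all valencies in this subgraph are at least three, then it is a generalized quadrangle.

### 2.2 Traces

Let $I$ be the point-line incidence matrix. Then $E=II^T$ acts on functions on points, and $E'=I^TI$ acts on functions on lines. Both have the eigenvalues $u$, $s+t$ and $0$, and $u$ is a simple eigenvalue belonging to the constant functions [PT09, 1.2.2].

The matrix $I$ identifies the two eigenspaces for $s+t$. Let $\chi(g)$ be the trace of an automorphism $g$ on this eigenspace. It is an integer, since the eigenspace is defined over $\mathbb Q$. We have
$$\operatorname{tr}(gE)=\operatorname{tr}(gE')=u+(s+t)\chi(g).\tag{1}$$
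In $\operatorname{tr}(gE)$ each fixed point contributes $t+1$, each point that is collinear with its image contributes $1$, and all other points contribute $0$. The dual description holds for $\operatorname{tr}(gE')$.

**Lemma 8.** *Let $s$ and $t$ be even. Then for every automorphism $g$ there is a chamber $(y,M)$ such that $y^g$ lies on $M$. If $G$ is chamber-transitive and $(x,L)$ is a chamber, then every element of $G$ is conjugate to an element of $G_xG_L$.*

*Proof.* The right-hand side of (1) is odd, hence non-zero. This gives the first claim. After conjugating $g$ we may assume that $(y,M)=(x,L)$. Since $G_L$ is transitive on the points of $L$, we have $x^g=x^a$ for some $a\in G_L$, and so $g\in G_xG_L$. ∎

**Lemma 9.** *Let $s+t$ be odd, and let $g$ be an involution that fixes no line. Then exactly $u$ lines meet their image under $g$.*

*Proof.* Let $R$ be the localization of $\mathbb Z$ at the prime 2. The projection onto the $(s+t)$-eigenspace of $E'$ is
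$$\pi=\frac{E'(u-E')}{(s+t)v}.$$
The denominator is odd, so $\pi$ is an idempotent matrix over $R$. It commutes with $g$.

Since $g$ fixes no line, the $R$-valued functions on lines form a free module over the group ring $R\langle g\rangle$. The image of $\pi$ is a direct summand of this module. As $R\langle g\rangle$ is a local ring, that image is free as well. Therefore $\chi(g)=0$, and the claim follows from (1). ∎

### 2.3 Normal subgroups

Let $G$ be chamber-transitive and let $(x,L)$ be a chamber. For a normal subgroup $K$ of $G$ we define
$$w(K)=\frac{|G|}{|G_xKG_L|},$$
and we let $k(K)$ be the number of points of the orbit $x^K$ on $L$. Both numbers are independent of the chamber, and $w(K)$ is unchanged under duality.

**Lemma 10.** *The number of $K$-orbits on points is $b=w(K)(s+1)/k(K)$, and*
$$\frac{u}{s+t}\,\bigl(w(K)-1\bigr)<b.$$

*Proof.* We have $b=|G:G_xK|$ and $k(K)=|G_L\cap G_xK|/|G_L\cap G_x|$. Thus $|G_xKG_L|=|G_xK|\,(s+1)/k(K)$, which gives the formula for $b$.

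The $K$-invariant functions on points form an $E$-invariant space of dimension $b$. In the basis of characteristic functions of orbits, every diagonal entry of $E$ equals $(t+1)k(K)$. So the trace of $E$ on this space is $u\,w(K)$. The eigenvalue $u$ occurs once, hence $s+t$ occurs with multiplicity $u(w(K)-1)/(s+t)$. This multiplicity is smaller than $b$. ∎

## 3 Groups of odd order

In this section we prove the following special case of Theorem 1.

**Proposition 11.** *No generalized quadrangle admits a chamber-transitive group of odd order.*

For the rest of the section we fix a counterexample with as few chambers as possible, and we let $G$ be a chamber-transitive group of odd order. Since $s+1$ and $t+1$ divide $|G|$, both $s$ and $t$ are even. The group $G$ is solvable [FT63], so a minimal normal subgroup $N$ is an elementary abelian $p$-group for an odd prime $p$. We put
$$C=C_G(N),\qquad H=G/C,\qquad w=w(C).$$
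Then $N$ is a faithful irreducible $\mathbb F_pH$-module. We first show that $H$ is large compared to $N$, and then go through the possibilities for this linear group.

### 3.1 The action of a minimal normal subgroup

**Lemma 12.** *After possibly interchanging points and lines, the following hold.*

1. *The group $N$ is the union of the line stabilizers $N_L$.*
2. *The group $N$ acts freely on points.*
3. *If $L_1,L_2,L_3$ are distinct lines through a point, then the product $N_{L_1}N_{L_2}N_{L_3}$ is direct.*

*Proof.* Let $(x,L)$ be a chamber. Suppose that there are $g\in N_x\setminus N_L$ and $h\in N_L\setminus N_x$. Then $x^h=x^{hg}$, so the distinct points $x$ and $x^h$ both lie on the distinct lines $L$ and $L^g$. This is impossible. By duality and chamber-transitivity we may therefore assume that $N_x\le N_L$ for every chamber $(x,L)$.

We claim that $N_L$ is transitive on the set $X$ of points of $x^N$ on $L$. The set $X$ is a block for the action of $G_L$ on the points of $L$, so $|X|$ is odd. The orbits of $N_L$ have odd size, so their number on $X$ is odd. If there is more than one, choose $g,h\in N$ such that $x,x^g,x^h$ lie in three different orbits on $X$. Then none of $g,h,g^{-1}h$ lies in $N_L$, so the lines $L,L^g,L^h$ are distinct. They meet pairwise in $x^g$, $x^h$ and $x^{gh}$. Since $x^g\neq x^h$, they form a triangle. This proves the claim.

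Consequently, if $g\in N$ and $x^g$ lies on $L$, then $g\in N_xN_L=N_L$. Together with Lemma 8 this proves the first statement. We also see that $N_x\ne N_L$: otherwise all vertex stabilizers in $N$ would be equal by connectedness, hence trivial, and $N$ would be trivial by the first statement.

Suppose that $N_x\ne1$. If $N_x$ fixes a point $y$, then $N_x=N_y$, because the two groups have the same order. So $N_x$ fixes all lines through $y$. A line $M$ fixed by $N_x$ contains a fixed point $y$ by Observation 7. Since $N$ is abelian, $N_x$ then fixes the $N_M$-orbit of $y$, which has at least three points. Hence the fixed subgraph of $N_x$ is a smaller generalized quadrangle. Every element of $G$ that maps $x$ to a fixed point normalizes $N_x$, so $N_G(N_x)$ is chamber-transitive on this quadrangle. This contradicts minimality and proves the second statement.

Finally, let $L_1,L_2,L_3$ be distinct lines through $x$. Their stabilizers in $N$ intersect pairwise trivially, by the second statement. If $g_1g_2=g_3$ with $1\ne g_i\in N_{L_i}$, then $x^{g_1}$ and $x^{g_3}$ are distinct points of $L_2^{g_1}$. Together with $x$ they form a triangle. ∎

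We put $k=|N_L|$. This is a power of $p$, and $k\geq3$.

**Lemma 13.**

1. *We have $(k-1)(kt+1)\le |N|-1\le (k-1)(t+1)w$. In particular,*
$$w\geq\frac{kt+1}{t+1}\geq\frac73 .$$
2. *We have $k^3\le|N|<(t+1)^3$ and $|H|>|N|^{2/3}$.*
3. *We have $s>t$.*

*Proof.* Fix a chamber $(x,L)$. By Lemma 12, the stabilizers of the other $t$ lines through $x$ map to subgroups of order $k$ in $N/N_L$, and these intersect pairwise trivially. Thus $|N|\geq k(1+t(k-1))$, which is the first inequality. Lemma 12 also gives $|N|\geq k^3$.

Lines in the same $C$-orbit have the same stabilizer in $N$. So the lines through $x$ lie in different $C$-orbits. By the dual of Lemma 10 there are $(t+1)w$ such orbits, each consisting of $v/w$ lines. In particular there are at most $(t+1)w$ different subgroups $N_M$. They cover $N$, which completes the proof of the first statement.

The group $H$ is transitive on the $C$-orbits of lines, so
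$$|H|\geq(t+1)w\geq\frac{|N|-1}{k-1}>\frac{|N|}{k}\geq|N|^{2/3}.$$
Since $N\le C$, we also have $|N|/k\le v/w$. With $v\le t^3+1$ we obtain
$$|N|\le\frac{k(t+1)v}{kt+1}<\frac{(t+1)(t^3+1)}{t}<(t+1)^3 .$$

For the last statement we apply Lemma 10 to $C$. We have $k(C)\geq k\geq3$ and $w\geq(3t+1)/(t+1)$. Therefore
$$s+t>3(t+1)\Bigl(1-\frac1w\Bigr)\geq\frac{6t(t+1)}{3t+1}>2t.\qquad∎$$

### 3.2 The linear group

**Lemma 14.** *The linear group $H$ is primitive on $N$.*

*Proof.* Suppose that $H$ permutes the summands of a decomposition $N=N_1\oplus\dots\oplus N_m$ with $m>1$. It does so transitively, so $m$ is odd and $m\geq3$.

Some line stabilizer $N_L$ meets a summand non-trivially, because these stabilizers cover $N$. By transitivity on lines, all of them do. So for a given point $x$ there is a summand $N_i$ that meets $N_L$ non-trivially for $j\geq(t+1)/m$ lines $L$ through $x$.

Choose a subgroup of order $p$ in each of these $j$ intersections. Passing to the quotient by one of them, as in the proof of Lemma 13, we get
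$$|N_i|\geq p\bigl(1+(j-1)(p-1)\bigr)\geq3j.$$
Since $3^m\geq m^3$, it follows that $|N|\geq(3j)^m\geq(mj)^3\geq(t+1)^3$. This contradicts Lemma 13. ∎

We recall the structure of a primitive solvable linear group $H$ of odd order [MW93, Corollaries 1.10 and 2.6]. Let $F$ be its Fitting subgroup, let $Z=Z(F)$, and let $A=C_H(Z)$. Then the following hold.

- The group $Z$ is cyclic and spans a subfield of $\operatorname{End}(N)$, say of order $q=p^d$. The quotient $H/A$ embeds in the Galois group of this field.
- We have $|F:Z|=e^2$ for an integer $e$ whose prime divisors divide $|Z|$, and $|N|\geq q^e$.
- The group $F/Z$ is a direct sum of symplectic spaces over prime fields. The quotient $A/F$ acts on it faithfully and completely reducibly, preserving the forms.

We also use the theorem of Pálfy and Wolf: a solvable group acting faithfully and completely reducibly on a finite vector space $V$ has order at most $|V|^{9/4}$ [MW93, Theorem 3.5].

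**Lemma 15.** *The quotient $H/Z$ is cyclic, and its order $m$ satisfies $p^m\le|N|$.*

*Proof.* If $e=1$, then $A=Z$ and the claim follows from the first item above. So suppose that $e\geq3$.

Then $q-1$ has an odd prime divisor, so $q\notin\{3,5,9\}$. Hence $q\geq7$ and $q/d\geq7$. As $|Z|$ is an odd divisor of $q-1$, we have $|Z|<q/2$. Lemma 13 now gives
$$q^{2e/3}\le|N|^{2/3}<|H|<\tfrac12\,d\,q\,e^2\,|A/F|,$$
and therefore
$$7^{2e/3-1}<\tfrac12\,e^2\,|A/F|.\tag{2}$$

If $e\geq15$, then $|A/F|\le e^{9/2}$ by the theorem of Pálfy and Wolf, applied to the primary components of $F/Z$. This violates (2).

If $e=9$, then $A/F$ is a subgroup of odd order in $\mathrm{Sp}_4(3)$, so $|A/F|\le405$. Again (2) fails, since $7^5=16807>\tfrac12\cdot81\cdot405$.

Otherwise $e\in\{3,5,7,11,13\}$, and $A/F$ is a completely reducible subgroup of odd order in $\mathrm{SL}_2(e)$. Its order is then prime to $e$, so it divides the odd part of $e^2-1$. These odd parts are $1,3,3,15,21$, and (2) fails in each case. ∎

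*Proof of Proposition 11.* Fix a chamber $(x,L)$. Let $Z_0$ be the product of the intersections of $Z$ with the images of $G_x$ and $G_L$ in $H$. Since $Z$ is cyclic, $Z_0$ is normal in $H$. Let $K$ be its preimage in $G$. Then $G_xKG_L=G_xCG_L$, so $w(K)=w$.

Write bars for images in $\bar G=G/K$. The groups $\bar G_x$ and $\bar G_L$ meet $\bar Z=Z/Z_0$ trivially, so they have order at most $m$. Hence the number of $K$-orbits on points is
$$|\bar G:\bar G_x|=w\,\frac{|\bar G_x\bar G_L|}{|\bar G_x|}\le wm .$$
Since $s>t$, we have $u/(s+t)>(t+1)/2$. Lemma 10 and $w\geq7/3$ yield
$$t+1<\frac{2wm}{w-1}\le\frac72\,m.\tag{3}$$

The groups $G_x$ and $G_L$ generate $G$, and $\bar G/\bar Z$ is abelian. So $\bar G_x\bar G_L$ meets every coset of $\bar Z$ in the same number $c$ of elements. We have $c\le m$ and $|\bar Z|=wc$.

By Lemma 8, every element of $\bar Z$ is conjugate to one of the $c$ elements of $\bar Z\cap\bar G_x\bar G_L$. One of these is the identity, and the others have at most $m$ conjugates each. Thus $wc\le1+(c-1)m$, and so
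$$w\le m-1+\frac1m.\tag{4}$$
Moreover, Lemma 13 gives
$$k-1\le\tfrac32(w-1),\qquad p^m\le|N|\le1+(k-1)(t+1)w.\tag{5}$$

The number $m$ is odd, and $m\neq1$ by (4). Three cases remain.

- If $m=3$, then $w\le7/3$. Lemma 13 forces $k=3$ and $t=2$. Then $|N|\le15$ by (5), contradicting $|N|\geq k^3$.
- If $m=5$, then $w\le21/5$ and $t+1\le17$. By (5) we have $k=p\in\{3,5\}$ and $p^5\le1+72(p-1)$, which is false.
- If $m\geq7$, then (3), (4) and (5) give $3^m\le|N|<\tfrac{21}{4}m^3$, which is also false. ∎

## 4 Involutions

In this section we deduce Theorem 1 from Proposition 11. If a line stabilizer induces a group of odd order on the line, then all involutions are of the following kind.

**Definition 16.** An involution of a generalized quadrangle is called *full* if it fixes every point on each of its fixed lines.

In particular, an involution without fixed lines is full.

**Lemma 17.** *Let $s$ be even and let $g$ be a full involution. Then every line that is not fixed by $g$ meets its image and contains exactly one fixed point.*

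*Proof.* Suppose that $M$ and $M^g$ are disjoint. Then $g$ permutes the $s+1$ lines meeting both, so it fixes one of them. As $g$ is full, it fixes the point in which this line meets $M$. That point also lies on $M^g$, a contradiction.

So if $M\neq M^g$, the two lines meet, and their common point is fixed. A line with two fixed points is fixed, so there is no other fixed point on $M$. ∎

**Lemma 18.** *A generalized quadrangle with $s$ even and $t$ odd has no full involution.*

*Proof.* Let $g$ be a full involution. If $g$ fixes no line, then all $(t+1)v$ lines meet their image, by Lemma 17. By Lemma 9 this number equals $(t+1)(s+1)$. So $t=1$, which is excluded.

Hence $g$ fixes a line. Since $g$ is full and non-trivial, connectedness provides a point $x$ that lies on a fixed line $L$ and on a line $M$ that is not fixed. Let $Y$ be the set of fixed points that are neither equal to $x$ nor collinear with $x$. We count $Y$ in two ways.

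Each point of $Y$ is collinear with exactly one of the $s$ points $y\neq x$ on $M$. Such a point $y$ is not fixed, so no line through it is fixed. By Lemma 17, each of the $t$ lines through $y$ other than $M$ contains exactly one fixed point, and this point lies in $Y$. Thus $|Y|=st$.

Each point of $Y$ is also collinear with exactly one of the $s$ points $y\neq x$ on $L$, and the joining line is fixed. Let $n_y$ be the number of fixed lines through $y$ other than $L$. Each of them contains $s$ points of $Y$. Comparing the two counts gives
$$t=\sum_y n_y .$$
The involution permutes the $t$ lines through $y$ other than $L$, so each $n_y$ is odd. The sum has an even number $s$ of terms, so it is even. This contradicts the assumption on $t$. ∎

*Proof of Theorem 1.* Take a counterexample with as few chambers as possible. By duality we may assume that line stabilizers induce groups of odd order on the points of their lines. These groups are transitive, so $s$ is even. Moreover, a 2-subgroup of $G$ that fixes a line fixes all of its points. In particular, every involution in $G$ is full.

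By Proposition 11 the group $G$ contains an involution, and by Lemma 18 the number $t$ is even. The number $uv$ of chambers is therefore odd, so a Sylow 2-subgroup $S$ of $G$ fixes a chamber $c$. Let $W$ be the subgroup generated by all involutions in $S$, and let $\Sigma$ be its fixed subgraph.

We first show that $N_G(W)$ is chamber-transitive on $\Sigma$. Suppose that $W$ fixes $c^g$. Then $W^{g^{-1}}\le G_c$, so $W^{g^{-1}h}\le S$ for some $h\in G_c$. This conjugate is generated by involutions and has the same order as $W$, so it equals $W$. Thus $h^{-1}g$ normalizes $W$ and maps $c$ to $c^g$.

Next, let $z$ be an involution in the center of $S$, and let $M$ be a line that is not fixed by $z$. We claim that $W$ fixes the common point $y$ of $M$ and $M^z$. Let $h\in S$ be an involution. Every non-trivial element of $\langle z,h\rangle$ is a full involution. By Lemma 17, any two lines in the $\langle z,h\rangle$-orbit of $M$ meet. As there are no triangles, all these lines pass through $y$. Hence $h$ fixes $y$, which proves the claim.

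The graph $\Sigma$ is connected, and each of its lines has valency $s+1$. Its points have a common valency by chamber-transitivity, and this valency is odd because $t$ is even. Suppose that it equals one. Then $\Sigma$ consists of a single line $L$ and its points. By the claim, $z$ fixes every line disjoint from $L$. Each point not on $L$ lies on $t\geq2$ such lines, so $z$ fixes all points, a contradiction.

So all valencies in $\Sigma$ are at least three, and $\Sigma$ is a smaller generalized quadrangle. The group induced by $N_G(W)$ is chamber-transitive on it, and its line stabilizers induce groups of odd order on their lines. This contradicts minimality. ∎

## 5 Chamber-transitive geometries

In this section we apply Theorem 1 to residues in geometries of higher rank. Geometries of Coxeter type are understood in the sense of [Tit81]; in particular, they are residually connected. A geometry is *thick* if every panel contains at least three chambers, and *locally finite* if its rank two residues are finite. The stabilizer of a residue in a chamber-transitive group is chamber-transitive on that residue.

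### 5.1 Geometries of type $C_3$

**Definition 19.** A geometry of type $C_3$ has three types of elements, called points, lines and planes. The residue of a plane is a projective plane, the residue of a line is a complete bipartite graph, and the residue of a point is a generalized quadrangle.

Let $\Delta$ be a finite thick geometry of this type. Its planes have a common order $s$, and each of its lines lies in the same number $t+1$ of planes. The residue of a point $a$ is then a quadrangle of order $(s,t)$. The points of this quadrangle are the lines through $a$, and its lines are the planes through $a$.

We use the following reduction from [Pas93], see also [Yos96]. It builds on [Asc84], [LP89] and Kantor's theorem on flag-transitive projective planes [Kan87]. Through these results it depends on the classification of finite simple groups.

**Theorem 20 (Pasini).** *Let $\Delta$ be a finite thick $C_3$-geometry that is neither a building nor the $A_7$-geometry, and assume that $G=\operatorname{Aut}(\Delta)$ is chamber-transitive. Then $s$ is even, and the stabilizer of a plane induces on its residue a Frobenius group of order $(s+1)(s^2+s+1)$.*

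*Proof of Theorem 2.* Suppose that $\Delta$ is a counterexample, and let $G=\operatorname{Aut}(\Delta)$. Choose a point $a$ and a plane $\pi$ through $a$. The group $G_a$ induces a chamber-transitive group on the quadrangle that is the residue of $a$. In this quadrangle $\pi$ is a line, its stabilizer is the image of $G_a\cap G_\pi$, and its neighbours are the lines of $\pi$ through $a$.

By Theorem 20, the group $G_\pi$ induces a group of odd order on the residue of $\pi$. Hence $G_a\cap G_\pi$ induces a group of odd order on these neighbours. This contradicts Theorem 1. ∎

**Remark 21.** Yoshiara's theorem shows that $t$ would be odd in a counterexample. So Theorem 2 also follows from [Yos96] together with Theorem 20 and Lemma 18. Section 3 makes the proof independent of [Yos96], and it is needed for Corollary 4.

### 5.2 Geometries of Euclidean type

*Proof of Corollary 3.* In an irreducible Euclidean diagram of rank at least four, every edge lies in a subdiagram of type $A_3$ or $C_3$, and there is no subdiagram of type $H_3$. The corresponding residues of $\Delta$ are finite, since they are locally finite and of spherical type.

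Residues of type $A_3$ are projective spaces [Tit81]. Residues of type $C_3$ are buildings or copies of the $A_7$-geometry, by Theorem 2. In all these geometries the rank two residues are Moufang. The remaining rank two residues of $\Delta$ are complete bipartite graphs, which are Moufang as well.

If no residue is the $A_7$-geometry, then the universal 2-cover of $\Delta$ is a building [Tit81]. It is thick, irreducible, Euclidean and of dimension at least three. Hence it is a Bruhat–Tits building [Tit86, Wei09]. ∎

*Proof of Corollary 4.* In a chamber-regular action on a quadrangle of order $(s,t)$, the vertex stabilizers have orders $s+1$ and $t+1$. Both are even by Theorem 1.

Now let $\Gamma$ be a type-preserving, chamber-regular lattice on a locally finite $\tilde C_2$-building. Every edge of the building has a special vertex. The link of that vertex is a finite generalized quadrangle, on which its stabilizer in $\Gamma$ acts chamber-regularly. The number of chambers containing the edge is one of the two valencies of this link, so it is even. ∎

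## References

[Asc84] M. Aschbacher, *Finite geometries of type $C_3$ with flag-transitive groups*, Geom. Dedicata 16 (1984).

[Ben70] C. T. Benson, *On the structure of generalized quadrangles*, J. Algebra 15 (1970).

[BFL26] T. C. Burness, T. Feng and J. Lu, *Primitive flag-transitive generalized quadrangles*, arXiv:2610.38819.

[BLS21] J. Bamberg, C. H. Li and E. Swartz, *A classification of finite locally 2-transitive generalized quadrangles*, Trans. Amer. Math. Soc. 374 (2021).

[DT06] S. De Winter and K. Thas, *Generalized quadrangles with an abelian Singer group*, Des. Codes Cryptogr. 39 (2006).

[FH64] W. Feit and G. Higman, *The nonexistence of certain generalized polygons*, J. Algebra 1 (1964).

[FT63] W. Feit and J. G. Thompson, *Solvability of groups of odd order*, Pacific J. Math. 13 (1963).

[Kan87] W. M. Kantor, *Primitive permutation groups of odd degree, and an application to finite projective planes*, J. Algebra 106 (1987).

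[Kan91] W. M. Kantor, *Automorphism groups of some generalized quadrangles*, in: Advances in Finite Geometries and Designs, Oxford University Press, 1991.

[KLT87] W. M. Kantor, R. A. Liebler and J. Tits, *On discrete chamber-transitive automorphism groups of affine buildings*, Bull. Amer. Math. Soc. 16 (1987).

[LP89] G. Lunardon and A. Pasini, *A result on $C_3$ geometries*, European J. Combin. 10 (1989).

[MW93] O. Manz and T. R. Wolf, *Representations of Solvable Groups*, Cambridge University Press, 1993.

[Neu84] A. Neumaier, *Some sporadic geometries related to $PG(3,2)$*, Arch. Math. 42 (1984).

[Pas93] A. Pasini, *Flag-transitive $C_3$-geometries*, Discrete Math. 117 (1993).

[PT09] S. E. Payne and J. A. Thas, *Finite Generalized Quadrangles*, 2nd edition, European Mathematical Society, 2009.

[Sei73] G. M. Seitz, *Flag-transitive subgroups of Chevalley groups*, Ann. of Math. 97 (1973).

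[ST25] F. Stamer and T. Titz Mite, *On chamber-regular $\tilde C_2$-lattices*, arXiv preprint, November 2025.

[SV08] C. Schneider and H. Van Maldeghem, *Primitive flag-transitive generalized hexagons and octagons*, J. Combin. Theory Ser. A 115 (2008).

[Tim87] F. G. Timmesfeld, *Locally finite classical Tits chamber systems of large order*, Invent. Math. 87 (1987).

[Tim89] F. G. Timmesfeld, *Classical locally finite Tits chamber systems of rank 3*, J. Algebra 124 (1989).

[Tit81] J. Tits, *A local approach to buildings*, in: The Geometric Vein, Springer, 1981.

[Tit86] J. Tits, *Immeubles de type affine*, in: Buildings and the Geometry of Diagrams, Lecture Notes in Math. 1181, Springer, 1986.

[Wei09] R. M. Weiss, *The Structure of Affine Buildings*, Princeton University Press, 2009.

[Yos96] S. Yoshiara, *On flag-transitive anomalous $C_3$-geometries*, J. Algebraic Combin. 5 (1996).
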